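\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Reg}{\mathsf{R}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\Var}{\operatorname{Var}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On the low-degree threshold of mean-field spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest energy that low-degree polynomial algorithms can reach in mixed $p$-spin glasses. The model may have Ising or spherical spins, odd interactions, external fields, and several species with a non-convex covariance. We give a variational formula for a threshold $\ALG$. Polynomials of bounded degree come arbitrarily close to it, while polynomials of degree $o(N)$ exceed it by a fixed amount only with vanishing probability. For one Ising species $\ALG$ is the infimum of the Parisi functional over non-monotone order parameters. Hardness follows from a chaos property: any rule that selects a configuration above $\ALG$ is unstable once a fraction much larger than $1/N$ of the disorder is refreshed. To prove it we attach to the algorithm a multiscale measure on the couplings, under which the overlap is synchronized with the scales and has only small gaps.
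\end{abstract}

\section{Introduction}\label{sec:intro}

The Hamiltonian of a mixed $p$-spin glass is a random polynomial in $N$ spins. Its maximum is given by a zero-temperature Parisi formula \cite{AC}, but efficient algorithms may have to stop at a lower energy. The best known ones are the Hessian ascent of Subag \cite{Subag} and the incremental message passing of Montanari \cite{Montanari}, extended in \cite{EMS,SellkeField,HS3}. The energy they reach is usually called $\ALG$. It equals the maximum when the overlap distribution has no gaps, a property recently established for the Sherrington--Kirkpatrick (SK) model \cite{Lopatto,Chen}. In general it is smaller, and it is conjectured that no efficient algorithm does better.

The main evidence is due to Huang and Sellke. With a branching version of the overlap gap property of \cite{GS}, they proved that $\ALG$ cannot be exceeded by algorithms that are Lipschitz in the couplings. Their results cover even Ising models \cite{HS1} and multi-species spherical models \cite{HS2}. The argument needs the overlap between the outputs on two correlated samples of the disorder to concentrate.

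The standard test class in average-case complexity is wider: it consists of the algorithms whose output is a polynomial of low degree in the couplings, degree $D$ being a proxy for running time roughly $e^{D}$ \cite{Wein}. For these the overlap need not concentrate, since a polynomial can use part of the couplings to switch between unrelated strategies. Gamarnik, Jagannath and Wein \cite{GJW} proved low-degree hardness near the maximum for pure even models with $p\geq4$. Huang and Sellke \cite{HS4} strengthened it to a vanishing success probability at all degrees $o(N)$, again at energies that do not match the algorithms. To our knowledge the only sharp result is that of Sellke \cite{SellkeLD}, for polynomials of \emph{constant} degree in the \emph{pure spherical} model. The problem we solve is to find the low-degree threshold for general mixtures, for Ising spins, and for degrees growing with $N$.

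Our starting point is the analysis of the multiscale SK model \cite{CM} by Camilli, Contucci, Mingione and Tantari \cite{CCMT}. There the couplings are a sum of independent families with variances $\gamma_\ell^2-\gamma_{\ell-1}^2$, and each family is reweighted, given the slower ones, by a probability tilt $f_\ell$. The order parameter is synchronized with the scale, in the sense of \cite{Panchenko}. The gap between the overlaps at two consecutive scales is the conditional variance of the magnetization, and it is compared with the increment of the cavity field variance $\gamma_\ell^2x_\ell$. In \cite{CCMT} the scales and the tilts are prescribed by the physics, and these facts give a lower bound on the gaps. We use the same structure in the opposite direction. The output of an algorithm takes the place of the Gibbs magnetization, and we \emph{choose} the scales and the tilts so as to force synchronization and make all the gaps small.

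The heuristic picture is the following. A polynomial of degree $D$ hardly moves when a fraction $1/D$ of the disorder is refreshed. While a fraction $\tau$ is refreshed it can therefore switch strategy about $D\tau$ times, and a tilt of size $e^{O(D\tau)}$ suppresses these switches. We place a scale at the first $\tau$ at which the tilted output has a small prescribed variance. The tilted average of the output is a new algorithm, which depends on the slower couplings only. The main point is that it is as stable as the original one, up to a constant factor, so that the construction can be repeated. The total tilt is $e^{O(D)}$, and for $D=o(N)$ this cannot change the energy landscape at order $N$.

Theorem~\ref{thm:sync} carries out this construction. Theorem~\ref{thm:chaos} deduces that every selection of configurations above $\ALG$ is chaotic, and Theorem~\ref{thm:threshold} that $\ALG$ is the exact threshold at all diverging degrees $o(N)$. For multi-species Ising models, such as the bipartite SK model, we know of no earlier determination of the threshold even for Lipschitz algorithms. Proposition~\ref{prop:parisi} recovers the familiar formulas for one species.

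Section~\ref{sec:defs} sets up the model, the multiscale measures and the variational formula. Section~\ref{sec:results} contains the statements, Section~\ref{sec:proofs} their proofs, and Section~\ref{sec:conclusions} some open questions.

\section{Definitions}\label{sec:defs}

We partition $\{1,\dots,N\}$ into species $I_1,\dots,I_n$ with $|I_s|=\lambda_sN$, for fixed rational $\lambda_s>0$, and write $s(i)$ for the species of the site $i$. The Euclidean norm is $|\cdot|$. For $u,u'\in\R^N$ we set
\[
\|u\|=\frac{|u|}{\sqrt N},\qquad q^s(u,u')=\frac1{|I_s|}\sum_{i\in I_s}u_iu_i',\qquad q=(q^s)_{s\leq n}.
\]
Each species is either \emph{Ising}, with $\sigma_i=\pm1$ for $i\in I_s$, or \emph{spherical}, with $q^s(\sigma,\sigma)=1$. We denote by $\Sigma_N$ the configuration space, by $K_N$ its convex hull, and by $\Pi$ the nearest point projection onto $K_N$. Note that $\|u\|\leq1$ on $K_N$.

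The couplings $g=(g_{i_1\dots i_p})_{2\leq p\leq P}$ form a vector in some $\R^d$, with standard Gaussian law $\G$. Given real coefficients $\beta_{s_1\dots s_p}$ and fields $h_s$, the Hamiltonian and the energy per particle are
\begin{align*}
H_g(u)&=\sum_{p=2}^P N^{-\frac{p-1}2}\sum_{i_1,\dots,i_p}\beta_{s(i_1)\dots s(i_p)}\,g_{i_1\dots i_p}u_{i_1}\cdots u_{i_p}=:g\cdot\phi(u),\\
e_g(u)&=\frac1N\Big(H_g(u)+\sum_{i\leq N}h_{s(i)}u_i\Big).
\end{align*}
The aim is to maximize $e_g$. The covariance is
\begin{equation}\label{eq:cov}
\phi(u)\cdot\phi(u')=N\xi\big(q(u,u')\big),\qquad \xi(x)=\sum_{p=2}^P\sum_{s_1,\dots,s_p}\beta^2_{s_1\dots s_p}\prod_{j=1}^p\lambda_{s_j}x^{s_j},
\end{equation}
where $x=(x^s)_{s\leq n}$. We put $\xi^s=\lambda_s^{-1}\partial_s\xi$ and assume that no $\xi^s$ vanishes identically. No convexity of $\xi$ is assumed.

For $\tau>0$ let $g^\tau=e^{-\tau}g+\sqrt{1-e^{-2\tau}}\,z$, with $z$ an independent copy of $g$, and let $P_\tau(g,\cdot)$ be the law of $g^\tau$ given $g$.

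\begin{definition}[Algorithms]
An algorithm is a measurable map $\A(g,\omega)\in K_N$, where the seed $\omega$ is independent of the disorder. It has \emph{sensitivity} at most $D$ if
\[
\E\|\A(g,\omega)-\A(g^\tau,\omega)\|^2\leq D\tau\qquad\text{for all }\tau>0.
\]
It has \emph{degree} $D$ and \emph{size} $B$ if $\A=\Pi\circ\mathbf p$, where the $N$ components of $\mathbf p(g,\omega)$ are polynomials in $g$ of degree at most $D$ and $\E\|\mathbf p\|^2\leq B$.
\end{definition}

\begin{remark}\label{rem:hermite}
If $F=\sum_kF_k$ is the Hermite expansion of $F:\R^d\to\R^N$, then
\begin{equation}\label{eq:hermite}
\E\|F(g)-F(g^\tau)\|^2=2\sum_k(1-e^{-k\tau})\E\|F_k\|^2,\qquad \sum_kk\,\E\|F_k\|^2=\frac1N\E|\nabla F|^2_{\rm HS}.
\end{equation}
Hence degree $D$ and size $B$ imply sensitivity at most $2BD$. If $|\A(g)-\A(g')|\leq J|g-g'|$, the Jacobian has rank at most $N$, so that $|\nabla\A|_{\rm HS}^2\leq NJ^2$ and the sensitivity is at most $2J^2$.
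\end{remark}

\subsection{The multiscale measure of an algorithm}

Let $r\geq1$ and $0=\gamma_{-1}<\gamma_0<\dots<\gamma_r=1$. Given independent $z_0,\dots,z_r$ with law $\G$, define the standard Gaussian vectors $g_\ell$ by
\begin{equation}\label{eq:split}
\gamma_\ell\, g_\ell=\sum_{j=0}^\ell\sqrt{\gamma_j^2-\gamma_{j-1}^2}\;z_j .
\end{equation}
A \emph{multiscale measure} is specified by the scales $\gamma_\ell$ and by tilts $f_\ell=f_\ell(z_0,\dots,z_\ell)\geq0$ with $\E_{z_\ell}f_\ell=1$. Following \cite{CCMT}, its averages are defined backwards:
\[
\langle A\rangle^{(r)}=A,\qquad\langle A\rangle^{(\ell-1)}=\E_{z_\ell}f_\ell\,\langle A\rangle^{(\ell)},\qquad\langle A\rangle=\langle A\rangle^{(-1)}.
\]
We say that it has \emph{cost} at most $\Lambda$ if $\prod_\ell\sup f_\ell\leq e^\Lambda$. For a measurable $\A:\R^d\to K_N$ we set
\[
m_\ell=\langle\A(g_r)\rangle^{(\ell)}\in K_N,\qquad x_\ell=\langle q(m_\ell,m_\ell)\rangle\in[0,1]^n,\qquad 0\leq\ell\leq r.
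\]
Thus $x_\ell$ is the mean overlap of two outputs that share $z_0,\dots,z_\ell$. Since $(m_\ell)$ is a martingale, each $x_\ell^s$ is nondecreasing in $\ell$, and the gaps are variances:
\begin{equation}\label{eq:gap}
\sum_s\lambda_s(x^s_\ell-x^s_{\ell-1})=\big\langle\|m_\ell-m_{\ell-1}\|^2\big\rangle .
\end{equation}

\begin{definition}[Synchronization]
The multiscale measure is \emph{$(\delta,\theta)$-synchronized} with $\A$ if $\gamma_0\leq\theta$ and, almost surely under $\langle\cdot\rangle$,
\begin{itemize}
\item[(S1)] $|q^s(m_\ell,m_\ell)-x_\ell^s|\leq\theta$ for all $s$ and $\ell\geq0$;
\item[(S2)] $\big\langle\big(u\cdot(m_\ell-m_{\ell-1})/N\big)^2\big\rangle^{(\ell-1)}\leq\theta^2$ for all $\|u\|\leq1$ and $\ell\geq1$;
\item[(S3)] $\big\langle\|m_\ell-m_{\ell-1}\|^2\big\rangle^{(\ell-1)}\leq4\delta$ for all $\ell\geq1$.
\end{itemize}
\end{definition}

By (S1) and (S2), the overlap of two replicas is nearly determined by the last scale that they share. By (S3) and \eqref{eq:gap}, consecutive values of this overlap differ by $O(\delta)$.

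\subsection{The variational formula}

Let $\eta_0,\eta_1,\dots$ be independent standard Gaussian variables. A \emph{scheme} consists of an integer $r\geq1$ and, for each species $s$, of a sequence $0=w_0^s\leq\dots\leq w_r^s$ and a random variable $M^s=F^s(\eta_0,\dots,\eta_r)$. We require $|M^s|\leq1$ if $s$ is Ising and $\E(M^s)^2\leq1$ if $s$ is spherical. The overlaps and the value of the scheme are
\[
y_\ell^s=\E\big(\E[M^s\mid\eta_0,\dots,\eta_\ell]\big)^2,\qquad
\mathcal E=\sum_s\lambda_s\,\E\Big[M^s\Big(h_s+\sum_{\ell=1}^r\eta_\ell\sqrt{w_\ell^s-w^s_{\ell-1}}\Big)\Big].
\]

\begin{definition}[Threshold]
A scheme is \emph{$\delta$-admissible} if $w_\ell^s\leq\xi^s(y_{\ell-1})+\delta$ for all $s$ and $1\leq\ell\leq r$. We set
\begin{equation}\label{eq:ALG}
\ALG_\delta=\sup\{\mathcal E:\ \text{the scheme is $\delta$-admissible}\},\qquad \ALG=\lim_{\delta\downarrow0}\ALG_\delta .
\end{equation}
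\end{definition}

The numbers $\ALG_\delta$ are finite by the Cauchy--Schwarz inequality, and nondecreasing in $\delta$. Admissibility says that the cavity field used at a given scale has been generated by the overlap built at the previous ones.

\begin{remark}\label{rem:boundary}
The variable $\eta_0$ only supplies auxiliary randomness, and it can encode countably many independent variables. Using one of them, we may replace $M^s$ by $\operatorname{sign}(M^s+U)$, with $U$ uniform on $[-1,1]$, in the Ising case, or add centered noise to $M^s$ in the spherical case. The value is unchanged and, by Jensen's inequality, no $y_\ell^s$ decreases. Therefore one may impose $\E(M^s)^2=1$ in \eqref{eq:ALG}.
\end{remark}

\section{Results}\label{sec:results}

\subsection{Stability and synchronization}

We only need a very weak form of stability, which is allowed to hold on a rare event.

\begin{definition}
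Let $S\subset\R^d$ and $m:S\to K_N$ be measurable. The pair $(S,m)$ is \emph{$(\alpha,L)$-persistent} if there is $\tau\in[1/L,1]$ such that
\[
\PP\big(g\in S,\ g^\tau\in S,\ \|m(g)-m(g^\tau)\|\leq\alpha\big)\geq e^{-L\tau}.
\]
\end{definition}

\begin{theorem}[Synchronization]\label{thm:sync}
For $\delta,\theta\in(0,1)$ there are $\alpha>0$ and $C_*\geq1$, depending only on $\delta,\theta$ and $(\lambda_s)$, with the following property. Let $\A:\R^d\to K_N$ be measurable and let $(S,\A)$ be $(\alpha,L)$-persistent. Then there is a multiscale measure with $r\leq1+1/\delta$ and cost at most $C_*L$, which is $(\delta,\theta)$-synchronized with $\A$ and under which $g_r\in S$ almost surely.
\end{theorem}

The Hamiltonian plays no role in this statement. What matters below is that the cost is linear in $L$, for any number of scales.

\subsection{Chaos above the threshold}

\begin{theorem}[Chaos]\label{thm:chaos}
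For every $\varepsilon>0$ there are $\alpha,c>0$, depending only on $\varepsilon$ and on the model, with the following property. Let $\A:\R^d\to K_N$ be any measurable map, and let $S=\{g:e_g(\A(g))\geq\ALG+\varepsilon\}$. Then for all $N$ and all $\tau\in(0,1]$
\begin{equation}\label{eq:chaos}
\PP\big(g\in S,\ g^\tau\in S,\ \|\A(g)-\A(g^\tau)\|\leq\alpha\big)\leq e^{1-cN\tau}.
\end{equation}
\end{theorem}

No regularity of $\A$ is required. There may be exponentially many configurations above $\ALG+\varepsilon$, and the bound holds however one of them is chosen.

\subsection{The low-degree threshold}

\begin{theorem}[Threshold]\label{thm:threshold}
For every $\varepsilon>0$ there are constants $C,J,D_0$, independent of $N$, such that the following holds.
\begin{itemize}
\item[(i)] Every algorithm with sensitivity at most $D\in[1,N/2]$ satisfies
\[
\PP\big(e_g(\A(g,\omega))\geq\ALG+\varepsilon\big)\leq C\sqrt{\frac DN\log\frac ND}.
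\]
In particular this probability tends to zero for algorithms of degree $o(N)$ and bounded size.
\item[(ii)] For large $N$ there are a $J$-Lipschitz algorithm, and an algorithm of degree $D_0$ and size $1$, such that with probability at least $1-\varepsilon$ the output has energy at least $\ALG-\varepsilon$ and lies within $\|\cdot\|$-distance $\varepsilon$ of $\Sigma_N$.
\end{itemize}
\end{theorem}

Thus polynomials of degree $o(N)$ have the same threshold as Lipschitz algorithms. When all species are spherical, \eqref{eq:ALG} is therefore the Lipschitz threshold computed in \cite{HS2,HS3}.

\begin{remark}
Randomized rounding does not help. In an Ising model let $\sigma_i=\operatorname{sign}(\A_i+U_i)$, with the $U_i$ uniform on $[-1,1]$ and included in the seed. Then $\E\|\sigma(g)-\sigma(g^\tau)\|^2\leq2\sqrt{D\tau}$, and the proof of (i) with $1/N\ll\tau\ll1/D$ shows that $\sigma$ too succeeds with vanishing probability.
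\end{remark}

\begin{remark}
The range $o(N)$ cannot be enlarged when $\ALG$ is below the maximum (compare \cite{HS4}). On a fine net of $\Sigma_N$ with $e^{O(N)}$ points, consider the weights $G(u)\propto\exp\beta(Ne_g(u)+a\sqrt N\,\omega_u)$, where $a>0$ is small and the $\omega_u$ are independent standard Gaussians. Integration by parts in $\omega$ gives $1-\E\sum_uG(u)^2=O(1/(a\beta))$. For large $\beta$ the barycenter of $G$ is thus close to a near maximizer of $e_g$, with probability close to one. Its Jacobian has Hilbert--Schmidt norm $O(\beta N)$, so by \eqref{eq:hermite} it is well approximated by polynomials of degree $O(N)$.
\end{remark}

\subsection{Models with one species}

Let $n=1$. For a step function $\zeta:[0,1]\to[0,\infty)$, not necessarily monotone, let $\Phi_\zeta$ be the Cole--Hopf solution of
\[
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial^2_{b}\Phi+\zeta(t)(\partial_b\Phi)^2\big)=0,\qquad\Phi(1,b)=|b|,
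\]
and let $\mathcal P(\zeta)=\Phi_\zeta(0,h)-\frac12\int_0^1t\,\xi''(t)\zeta(t)\,dt$.

\begin{proposition}\label{prop:parisi}
For Ising spins, $\ALG=\inf_\zeta\mathcal P(\zeta)$. For spherical spins and $h=0$, $\ALG=\int_0^1\sqrt{\xi''(t)}\,dt$.
\end{proposition}

These are the algorithmic values of \cite{EMS,SellkeField} and of \cite{Subag}, respectively.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}

Unless stated otherwise, $C$ denotes a constant that depends only on the model and may change from line to line.

\begin{lemma}\label{lem:gauss}
Let $F,F_1,\dots,F_k$ be $J$-Lipschitz functions of a standard Gaussian vector.
\begin{itemize}
\item[(a)] If $0\leq f\leq e^\Lambda$, $\E f\leq1$ and $\Lambda\geq1$, then $\E f(F-\E F)^2\leq6J^2\Lambda$. In particular $\E fF\leq\E F+J\sqrt{6\Lambda}$ when $F\geq0$.
\item[(b)] $\E\max_aF_a\leq\max_a\E F_a+J\sqrt{2\log k}$.
\end{itemize}
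\end{lemma}

\begin{proof}
By Gaussian concentration, $\E f(F-\E F)^2\leq\int_0^\infty\min(1,2e^{\Lambda-t/(2J^2)})\,dt\leq6J^2\Lambda$. Part (b) is the usual bound on a maximum of sub-Gaussian variables.
\end{proof}

Let $\Reg(g)=\sup_{\|u\|\leq1}|\nabla^2H_g(u)|_{\rm op}$. This is a seminorm in $g$, bounded by $C|g|/\sqrt N$. Moreover $\E\,\Reg\leq C$, because a Gaussian tensor of fixed order has expected injective norm $O(\sqrt N)$. Since $H_g$ and $\nabla H_g$ vanish at the origin, for $\|u\|,\|u'\|\leq1$ we have
\begin{equation}\label{eq:lip}
|H_g(u)|\leq N\Reg(g),\qquad\|\nabla H_g(u)\|\leq\Reg(g),\qquad|H_g(u)-H_g(u')|\leq N\Reg(g)\|u-u'\|.
\end{equation}
By Lemma~\ref{lem:gauss}(a), a multiscale measure of cost at most $N$ satisfies
\begin{equation}\label{eq:reg}
\langle\Reg(g_\ell)^2\rangle+\langle\Reg(z_\ell)^2\rangle\leq C .
\end{equation}
Finally, let $\phi'$ be the differential of $\phi$. Differentiating \eqref{eq:cov} gives
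\begin{align}
\phi'(a)u\cdot\phi(b)&=\sum_s\xi^s(q(a,b))\sum_{i\in I_s}u_ib_i,\label{eq:d1}\\
\phi'(a)u\cdot\phi'(b)u'&=\sum_s\xi^s(q(a,b))\sum_{i\in I_s}u_iu'_i\qquad\text{if }q(u,b)=0.\label{eq:d2}
\end{align}

\subsection{Proof of Theorem \ref{thm:sync}}

In this subsection $C_1,C_2,\dots\geq1$ depend only on $\theta$ and $n$. Given $m:S\to K_N$ and a probability measure $\nu$ on $S$, we write $\nu(m)$ for the barycenter and $\Var_\nu(m)=\nu(\|m-\nu(m)\|^2)$. We call $\nu$ \emph{pure} if $u\cdot m/N$ has variance at most $\theta^2$ under $\nu$ whenever $\|u\|\leq1$. The first lemma is an elementary variant of the pinning lemmas of \cite{MontanariPin,RT}.

\begin{lemma}\label{lem:pure}
For every $\nu$ there is a pure probability measure $\nu^*\leq C_1\nu$ with $\Var_{\nu^*}(m)\leq\Var_\nu(m)$. It can be chosen as a measurable function of $\nu$.
\end{lemma}

\begin{proof}
If $\nu$ is not pure, take the first $u$ in a fixed dense sequence of the unit ball such that $X=u\cdot(m-\nu(m))/N$ satisfies $\nu(X^2)>\theta^2$. Since $|X|\leq2$ and $\nu(X)=0$, we have $\nu(X_+)=\nu(X_-)\geq\theta^2/4$. Hence the events $\{X>0\}$ and $\{X\leq0\}$ have probabilities $p_\pm\geq\theta^2/8$. The conditional mean of $m$ given this partition has variance at least
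\[
(\theta^2/4)^2\big(p_+^{-1}+p_-^{-1}\big)\geq\theta^4/4.
\]
By the law of total variance, conditioning on one of the two events lowers $\Var(m)$ by at least $\theta^4/4$. We condition on the first one that does, and repeat. As $\Var_\nu(m)\leq1$, the procedure stops after at most $4/\theta^4$ steps. Take $C_1=(8/\theta^2)^{4/\theta^4}$.
\end{proof}

Partition $[0,1]^n$ into at most $(3/\theta)^n$ cubes of side at most $\theta/2$, called \emph{cells}, and set $T=\log(1/\theta)$. The next lemma builds one scale. The observation that a whole path of successful and stable steps has a cost exponential only in its length is taken from \cite{HS4}. The third step of the proof is what allows the iteration.

\begin{lemma}\label{lem:scale}
Let $(S,m)$ be $(\sqrt\delta,L)$-persistent. There are $\tau'\in(0,T+1]$, a set $S'$ with $\G(S')\geq e^{-C_2L\tau'}$, and a probability kernel $(\nu_g)_{g\in S'}$ on $S$, such that for all $g\in S'$
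\[
\nu_g\leq e^{C_2L\tau'}P_{\tau'}(g,\cdot),\qquad\nu_g\text{ is pure},\qquad\Var_{\nu_g}(m)\leq4\delta .
\]
The self-overlaps $q(m'(g),m'(g))$ of the barycenters $m'(g)=\nu_g(m)$ all lie in one cell. Moreover, one of the following holds:
\begin{itemize}
\item[(a)] $\tau'\geq T$;
\item[(b)] $\Var_{\nu_g}(m)\geq\delta$ for all $g\in S'$, and $(S',m')$ is $(\sqrt\delta,C_3L)$-persistent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau$ be given by persistence and let $\rho=e^{-L\tau}$. Since $L\tau\geq1$, constant factors can be absorbed into powers of $\rho$.

\emph{Step 1: a chain with small steps.} For $V\subset S$ and $g\in S$ put
\[
V(g)=\{g'\in V:\|m(g)-m(g')\|\leq\sqrt\delta\},\quad d_V(g)=P_\tau(g,V(g)),\quad E(V)=\int_Vd_V\,d\G .
\]
By assumption $E(S)\geq\rho$. Let $V_0=S$, $V_{i+1}=\{g\in V_i:d_{V_i}(g)\geq\rho/4\}$ and $V=\bigcap_iV_i$. The law of $(g,g^\tau)$ is symmetric, hence $E(V_i)-E(V_{i+1})\leq\frac\rho2\G(V_i\setminus V_{i+1})$. Summing over $i$ and passing to the limit we obtain
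\[
\G(V)\geq E(V)\geq\rho/2,\qquad d_V\geq\rho/4\ \text{ on }V.
\]
For $g\in V$ let $Q(g,\cdot)$ be $P_\tau(g,\cdot)$ conditioned on $V(g)$. This is a Markov kernel on $V$, it satisfies $Q\leq(4/\rho)P_\tau$, and each of its steps moves $m$ by at most $\sqrt\delta$.

\emph{Step 2: the choice of the scale.} For $g\in V$ let $\nu_{g,0}$ be the point mass at $g$, and let $\nu_{g,j}=(\nu_{g,j-1}Q)^*$, in the notation of Lemma~\ref{lem:pure}. By the semigroup property,
\[
\nu_{g,j}\leq(4C_1/\rho)^jP_{j\tau}(g,\cdot).
\]
Let $j(g)\geq1$ be the first $j$ such that $\Var_{\nu_{g,j}}(m)\geq\delta$ or $j\tau\geq T$. At time $j(g)-1$ the variance is less than $\delta$. By Minkowski's inequality and Lemma~\ref{lem:pure}, at time $j(g)$ it is at most $(\sqrt\delta+\sqrt\delta)^2=4\delta$.

Since $\sum_{j\geq1}2^{-j}=1$, there is $j$ with $\G(g\in V:j(g)=j)\geq2^{-j}\G(V)$. We split this set according to the cell that contains the self-overlap of $\nu_{g,j}(m)$, and call $S'$ a piece of largest measure. Then $\G(S')\geq(\theta/3)^n2^{-j}\rho/2$. With $\tau'=j\tau$ and $\nu_g=\nu_{g,j}$, all the claims that precede the alternative hold. If (a) fails, then $\Var_{\nu_g}(m)\geq\delta$ on $S'$ by the definition of $j(g)$.

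\emph{Step 3: the barycenter is persistent.} Assume $\tau'<T$ and let $k=\lceil32/\theta^2\rceil$. Sample $g\sim\G$ and, given $g$, independent $g^1,\dots,g^k$ with law $P_{\tau'}(g,\cdot)$. Consider the event
\[
B(g)=\Big\{g\in S',\ \ g^1,\dots,g^k\in S,\ \ \Big\|m'(g)-\frac1k\sum_{a\leq k}m(g^a)\Big\|\leq\frac{\sqrt\delta}2\Big\}.
\]
For $g\in S'$, Chebyshev's inequality gives it probability at least $1-16/k\geq1/2$ under $\nu_g^{\otimes k}$. The bounds on $\nu_g$ and on $\G(S')$ then yield
\[
\PP(B(g))\geq\tfrac12e^{-(k+1)C_2L\tau'}.
\]
Let $\tilde g$ be a conditionally independent copy of $g$ given $g^1,\dots,g^k$. Then
\[
\PP\big(B(g)\cap B(\tilde g)\big)=\E\big[\PP(B(g)\mid g^1,\dots,g^k)^2\big]\geq\PP(B(g))^2\geq e^{-C_4L\tau'}.
\]
On this intersection $g,\tilde g\in S'$ and $\|m'(g)-m'(\tilde g)\|\leq\sqrt\delta$.

Given $g^1,\dots,g^k$, each coordinate of $g$ has variance $(1+k/(e^{2\tau'}-1))^{-1}$. Hence the Gaussian pair $(g,\tilde g)$ has the law of $(g,g^{\tau''})$, with
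\[
\tau''=\log\Big(1+\frac{e^{2\tau'}-1}k\Big).
\]
Since $e^{2\tau'}\leq\theta^{-2}\leq k$, we have $\tau'/k\leq\tau''\leq1$. With $C_3=kC_4$ we get $C_3L\tau''\geq C_4L\tau'\geq1$, which proves (b).
\end{proof}

We can now prove the theorem. Take $\alpha=\min(\sqrt\delta,\theta\min_s\sqrt{\lambda_s}/8)$, so that the self-overlaps of two points of $K_N$ at distance at most $\alpha$ differ by at most $\theta/4$ in each species. We split the event in the definition of persistence according to the cell that contains $q(\A(g),\A(g))$, and keep a most likely piece. This gives a subset $S^\circ\subset S$, on which each $q^s(\A,\A)$ ranges in an interval of length $\theta$, such that $(S^\circ,\A)$ is $(\sqrt\delta,C_5L)$-persistent.

Apply Lemma~\ref{lem:scale} to $(S^\circ,\A)$, then to the resulting pair $(S',m')$, and so on, until alternative (a) occurs. In alternative (b),
\[
\|m'(g)\|^2=\nu_g(\|m\|^2)-\Var_{\nu_g}(m)\leq\sup_S\|m\|^2-\delta ,
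\]
so the number $r$ of applications is at most $1+1/\delta$. We label the sets backwards, from $S_r=S^\circ$ to $S_0$, and call $\nu^\ell$ and $\tau_\ell$ the kernel and the time that lead from $S_{\ell-1}$ to $S_\ell$.

Set $\gamma_r=1$ and $\gamma_{\ell-1}=e^{-\tau_\ell}\gamma_\ell$. Then $\gamma_0\leq e^{-T}=\theta$, and the vectors \eqref{eq:split} form a Markov chain with kernels $P_{\tau_\ell}$. Let $f_0=\mathbf 1(g_0\in S_0)/\G(S_0)$. For $\ell\geq1$ let $f_\ell$ be the density of $\nu^\ell_{g_{\ell-1}}$ with respect to $P_{\tau_\ell}(g_{\ell-1},\cdot)$, evaluated at $g_\ell$, with $f_\ell=1$ if $g_{\ell-1}\notin S_{\ell-1}$. The cost is at most $(r+1)(T+1)C_2C_3^rC_5L$.

Under this measure $g_\ell\in S_\ell$ for all $\ell$, and $m_\ell$ is the value at $g_\ell$ of the map attached to $S_\ell$. Property (S1) follows from the restrictions on the self-overlaps, (S2) from purity, and (S3) from the bound on the variances. \qed

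\subsection{Proof of Theorem \ref{thm:chaos}}

We first bound the energy under a synchronized measure. The proof relies on the uniform concentration of averages over nearly orthogonal replicas. This idea is due to Subag \cite{SubagFEL}. It was developed for Ising spins in \cite{CPS} and applied to algorithmic thresholds in \cite{HS2}.

\begin{proposition}\label{prop:energy}
Let $\theta\in(0,1/9)$ and $N\geq N_0(\theta)$. If a multiscale measure of cost at most $\Lambda\in[1,N]$ is $(\delta,\theta)$-synchronized with $\A$, then
\[
\big\langle e_{g_r}(\A(g_r))\big\rangle\leq\ALG_{C(\delta+r\theta)}+Cr^2\epsilon,\qquad\text{where }\ \epsilon=\theta^{1/5}+\sqrt{\Lambda/N}.
\]
\end{proposition}

Let $\Net=K_N\cap\theta\mathbb Z^N$, so that $|\Net|\leq(C/\theta)^N$ by a volume bound. Let $\hat m_\ell\in\Net$ be obtained by rounding the coordinates of $m_\ell$ towards zero. Rounding changes each overlap by at most $2\theta$. We define the nondecreasing sequences
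\[
w_\ell^s=\gamma_\ell^2\,\xi^s(x_\ell)-\gamma_0^2\,\xi^s(x_0).
\]
For a finitely supported law $\pi$ on $\R^2$ we set
\[
\mathcal C(\pi)=\max\big\{\E[\eta\,U']:\ (U,U')\sim\pi,\ \ \eta\text{ standard Gaussian and independent of }U\big\}.
\]
The maximum is attained by coupling $\eta$ and $U'$ monotonically given $U$. The function $\mathcal C$ is nonnegative, and it is concave because a mixture of allowed couplings is allowed. Let $\pi_\ell^s$ be the law of $(\hat m_{\ell-1,i},\hat m_{\ell,i})$ under $\langle\cdot\rangle$, with $i$ independent and uniform in $I_s$.

\begin{lemma}\label{lem:step}
Under the assumptions of Proposition~\ref{prop:energy}, for $1\leq\ell\leq r$,
\[
\frac1N\big\langle\gamma_\ell H_{g_\ell}(\hat m_\ell)-\gamma_{\ell-1}H_{g_{\ell-1}}(\hat m_{\ell-1})\big\rangle\leq\sum_s\lambda_s\sqrt{w_\ell^s-w_{\ell-1}^s}\;\mathcal C(\pi_\ell^s)+C\epsilon .
\]
\end{lemma}

\begin{proof}
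We abbreviate $g=g_{\ell-1}$, $z=z_\ell$, $a_s=(w^s_\ell-w^s_{\ell-1})^{1/2}$ and $\kappa=\sqrt\theta$. For $b,u\in\Net$ let
\[
\psi_b(u)=\phi(u)-\phi(b)-\phi'(b)(u-b),\qquad Y_b(u)=\gamma_{\ell-1}\,g\cdot\psi_b(u)+\sqrt{\gamma_\ell^2-\gamma_{\ell-1}^2}\;z\cdot\phi(u).
\]
By \eqref{eq:split},
\[
\gamma_\ell H_{g_\ell}(u)-\gamma_{\ell-1}H_g(b)=Y_b(u)+\gamma_{\ell-1}\nabla H_g(b)\cdot(u-b).
\]
We use this with $b=\hat m_{\ell-1}$ and $u=\hat m_\ell$. Since $\|\langle\hat m_\ell\rangle^{(\ell-1)}-\hat m_{\ell-1}\|\leq2\theta$, the last term has average at most $CN\theta$, by \eqref{eq:lip} and \eqref{eq:reg}. It remains to bound $\langle Y_{\hat m_{\ell-1}}(\hat m_\ell)\rangle$.

\emph{Step 1: restriction to a band.} From now on $b$ ranges over the points of $\Net$ with $|q(b,b)-x_{\ell-1}|_\infty\leq\kappa$. By (S1), $\hat m_{\ell-1}$ is one of them. Let
\[
\Net_b=\{u\in\Net:\ |q(u,u)-x_\ell|_\infty\leq\kappa,\ |q(u,b)-x_{\ell-1}|_\infty\leq\kappa\}.
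\]
Condition on $z_0,\dots,z_{\ell-1}$, and let $\hat m_\ell'$ be an independent copy of $\hat m_\ell$ under $\langle\cdot\rangle^{(\ell-1)}$. By (S1) and (S2),
\begin{equation}\label{eq:conc}
\big\langle|q(\hat m_\ell,\hat m_{\ell-1})-x_{\ell-1}|^2+|q(\hat m_\ell,\hat m'_\ell)-x_{\ell-1}|^2\big\rangle^{(\ell-1)}\leq C\theta^2 .
\end{equation}
Hence the event $\hat m_\ell\notin\Net_{\hat m_{\ell-1}}$ has probability at most $C\theta$. Since $|Y_b(u)|\leq CN(\Reg(g)+\Reg(z))$, this event contributes at most $CN\sqrt\theta$, by \eqref{eq:reg} and the Cauchy--Schwarz inequality. We may also discard the $b$ for which $\Net_b$ is empty.

The quantity $\psi_b(u)\cdot\psi_b(u')/N$ is a fixed polynomial in the overlaps among $u,u',b$. We evaluate it with \eqref{eq:d1} and \eqref{eq:d2} when $q(u,b)=q(u',b)=q(b,b)=x_{\ell-1}$. It follows that for $u,u'\in\Net_b$ and $R=q(u,u')$,
\begin{equation}\label{eq:psi}
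\frac1N\psi_b(u)\cdot\psi_b(u')=\xi(R)-\xi(x_{\ell-1})-\nabla\xi(x_{\ell-1})\cdot(R-x_{\ell-1})+O(\kappa).
\end{equation}

\emph{Step 2: a fixed center, without tilts.} If $|R^s|\leq x^s$ for all $s$, then $\xi(x)-\xi(R)\leq\nabla\xi(x)\cdot(x-R)$. Indeed $x^s-R^s\geq0$, and $\partial_s\xi\leq\partial_s\xi(x)$ on the segment from $R$ to $x$, because the coefficients of $\xi$ are nonnegative. On $\Net_b$ we have $|R^s|\leq x_\ell^s+\kappa$, so \eqref{eq:psi} gives
\begin{align*}
\E\big(Y_b(u)-Y_b(u')\big)^2&\leq2N\Big[\gamma_\ell^2\big(\xi(x_\ell)-\xi(R)\big)-\gamma^2_{\ell-1}\nabla\xi(x_{\ell-1})\cdot(x_\ell-R)\Big]+CN\kappa\\
&\leq2N\sum_s\lambda_sa_s^2(x_\ell^s-R^s)+CN\kappa\leq\sum_ia_{s(i)}^2(u_i-u_i')^2+CN\kappa .
\end{align*}
We apply the Sudakov--Fernique inequality to $Y_b$ and to the process $\sum_ia_{s(i)}G_iu_i+\sqrt{CN\kappa}\,G'_u$, where all the $G_i,G'_u$ are independent standard Gaussians. Since $\sqrt{\kappa\log(C/\theta)}\leq C\theta^{1/5}$, for every nonempty $\mathcal T\subset\Net_b$ we get
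\begin{equation}\label{eq:SF}
\E\max_{u\in\mathcal T}Y_b(u)\leq\E\max_{u\in\mathcal T}\sum_ia_{s(i)}G_iu_i+CN\theta^{1/5}.
\end{equation}

Let $\pi^s_{b,u}$ be the empirical law of $(b_i,u_i)_{i\in I_s}$, call $(\pi^s_{b,u})_{s\leq n}$ the \emph{type} of $u$, and set
\[
\Psi_b(u)=N\sum_s\lambda_sa_s\,\mathcal C(\pi^s_{b,u})\geq0.
\]
Take for $\mathcal T$ the points of $\Net_b$ with a given type, and let $u^*$ attain the maximum on the right of \eqref{eq:SF}. For $i$ uniform in $I_s$, the pair $(b_i,u_i^*)$ has the law prescribed by the type, and $G_i$ is a standard Gaussian independent of $b_i$. Hence the expected maximum on the right of \eqref{eq:SF} is at most the common value of $\Psi_b$ on $\mathcal T$.

For fixed $\theta$ there are $e^{O(\sqrt N\log N)}$ types. Indeed, a type is determined by the multiplicities of the $O(\sqrt N)$ points of $\theta\mathbb Z^2$ with norm at most $N^{1/4}$, and by the list of the remaining pairs. There are at most $2\sqrt N$ such pairs, each with $O(N)$ possible values. The function
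\[
\Xi_b(g,z)=\max_{u\in\Net_b}\big(Y_b(u)-\Psi_b(u)\big)_+
\]
and the maxima over single types are $C\sqrt N$-Lipschitz. Thus Lemma~\ref{lem:gauss}(b) gives $\E\,\Xi_b\leq CN\theta^{1/5}$ for $N\geq N_0(\theta)$.

\emph{Step 3: uniformity in the center and in the tilt.} Let $\mathcal D_b$ be the set of pairs of measurable functions $f:\R^d\to[0,e^\Lambda]$ and $u:\R^d\to\Net_b$ such that
\begin{equation}\label{eq:class}
\E_zf(z)\leq1,\qquad\big|\E_zf(z)\psi_b(u(z))\big|^2\leq C_0N\kappa ,
\end{equation}
where $C_0$ is fixed below. This set does not depend on $g$. Define
\[
\mathcal Y_b(g)=\sup_{(f,u)\in\mathcal D_b}\E_z\Big[f(z)\big(Y_b(u(z))-\Psi_b(u(z))\big)\Big]\geq0 .
\]
Lemma~\ref{lem:gauss}(a) in the variable $z$ gives $\mathcal Y_b\leq\E_z\Xi_b+C\sqrt{N\Lambda}$, hence $\E\mathcal Y_b\leq CN\epsilon$. By \eqref{eq:class}, $\mathcal Y_b$ is a supremum of affine functions of $g$ with slope at most $\sqrt{C_0N\kappa}$. This Lipschitz constant is small enough to allow a maximum over all centers. The two parts of Lemma~\ref{lem:gauss} give
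\begin{equation}\label{eq:unif}
\big\langle\max_b\mathcal Y_b(g)\big\rangle\leq CN\epsilon+\sqrt{C_0N\kappa}\,\Big(\sqrt{2\log|\Net|}+\sqrt{6\Lambda}\Big)\leq CN\epsilon .
\end{equation}

Now condition on $z_0,\dots,z_{\ell-1}$ and take $b=\hat m_{\ell-1}$, $f=f_\ell\,\mathbf 1(\hat m_\ell\in\Net_b)$, and $u=\hat m_\ell$ wherever $f>0$. We write the squared norm in \eqref{eq:class} as an average over two replicas. By \eqref{eq:psi} and \eqref{eq:conc}, it is at most $C_0N\kappa$ for a constant $C_0$ that depends only on the model. Therefore $(f,u)\in\mathcal D_b$, and
\[
\big\langle Y_b(\hat m_\ell)\mathbf 1(\hat m_\ell\in\Net_b)\big\rangle^{(\ell-1)}\leq\big\langle\Psi_b(\hat m_\ell)\big\rangle^{(\ell-1)}+\max_{b'}\mathcal Y_{b'}(g).
\]
The lemma follows by averaging, using \eqref{eq:unif} and the concavity of $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
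Fix a species $s$. The second marginal of $\pi^s_\ell$ is the first marginal of $\pi^s_{\ell+1}$, so the optimal couplings in the definitions of the $\mathcal C(\pi^s_\ell)$ can be glued into a Markov chain $U_0^s,(U_1^s,\eta_1),\dots,(U_r^s,\eta_r)$. Each $\eta_\ell$ is a standard Gaussian independent of the past. We can realize $U^s_\ell$ as a function of $U^s_{\ell-1}$, $\eta_\ell$ and an independent uniform variable, and encode $U^s_0$ and all these uniform variables in $\eta_0$. Then $M^s=U_r^s$ and the sequences $(w^s_\ell)$ form a scheme.

Since $(m_\ell)$ is a martingale, $|\E[U^s_\ell\mid U^s_{\ell-1}]-U^s_{\ell-1}|\leq2\theta$. By the Markov property, $\E[M^s\mid U_\ell^s,\eta_\ell]=\E[M^s\mid U^s_\ell]$ for $\ell\geq1$, and $|\E[M^s\mid U_\ell^s]-U_\ell^s|\leq2r\theta$ for $\ell\geq0$. As $U^s_\ell$ is a function of $\eta_0,\dots,\eta_\ell$, we obtain
\[
\E[M^s\eta_\ell]\geq\mathcal C(\pi^s_\ell)-2r\theta,\qquad y_\ell^s\geq\E\big(\E[M^s\mid U^s_\ell]\big)^2\geq x^s_\ell-6r\theta .
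\]
By \eqref{eq:gap} and (S3), $x_\ell^s\leq x_{\ell-1}^s+C\delta$. Each $\xi^s$ is nondecreasing and Lipschitz on $[0,1]^n$, hence
\[
w_\ell^s\leq\xi^s(x_\ell)\leq\xi^s(y_{\ell-1})+C(\delta+r\theta).
\]
The scheme is thus $C(\delta+r\theta)$-admissible.

We now sum Lemma~\ref{lem:step} over $\ell$. By \eqref{eq:lip}, \eqref{eq:reg} and $\gamma_0\leq\theta$, the term $\gamma_0H_{g_0}(\hat m_0)$ and the replacement of $\A(g_r)=m_r$ by $\hat m_r$ cost at most $CN\theta$ on average. The external fields contribute $\sum_s\lambda_sh_s\E M^s$ to $\langle e_{g_r}(\hat m_r)\rangle$. Altogether $\langle e_{g_r}(\A(g_r))\rangle\leq\mathcal E+Cr^2\epsilon$.
\end{proof}

We conclude the proof of Theorem~\ref{thm:chaos}. Let $C$ be the constant of Proposition~\ref{prop:energy}. Choose $\delta\in(0,1)$ with $\ALG_{2C\delta}\leq\ALG+\varepsilon/4$, and let $r_0=1+1/\delta$. Next choose $\theta<1/9$ with $r_0\theta\leq\delta$ and $Cr_0^2\theta^{1/5}\leq\varepsilon/4$. Let $\alpha$ and $C_*$ be given by Theorem~\ref{thm:sync}. Finally choose $c>0$ such that $c\leq1/N_0(\theta)$, $C_*c\leq1$ and $Cr_0^2\sqrt{C_*c}\leq\varepsilon/4$.

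Suppose that \eqref{eq:chaos} fails. Then $cN\tau>1$, so $N\geq N_0(\theta)$ and $(S,\A)$ is $(\alpha,cN)$-persistent. Theorem~\ref{thm:sync} gives a synchronized multiscale measure of cost at most $C_*cN$, under which $e_{g_r}(\A(g_r))\geq\ALG+\varepsilon$ almost surely. By Proposition~\ref{prop:energy} the average of this energy is at most $\ALG+3\varepsilon/4$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:threshold}}

\emph{Part (i).} Let $S_\omega$ be the set of Theorem~\ref{thm:chaos} for the map $\A(\cdot,\omega)$, and let $p=\PP(g\in S_\omega)$. By reversibility and Jensen's inequality,
\[
\PP(g\in S_\omega,\ g^\tau\in S_\omega)=\E\big[P_{\tau/2}(g,S_\omega)^2\big]\geq p^2 .
\]
Theorem~\ref{thm:chaos} for each $\omega$ and Markov's inequality then give $p^2\leq e^{1-cN\tau}+D\tau/\alpha^2$. Take $\tau=\log(N/D)/(cN)$, which is at most $1$ for large $N$. The remaining values of $N$ are covered by enlarging $C$.

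\medskip\noindent\emph{Part (ii).} We use an incremental algorithm in the spirit of \cite{Subag,Montanari,EMS}, and analyze it by Gaussian conditioning as in \cite{Bolthausen}.

Fix $\delta>0$. By Remark~\ref{rem:boundary} and approximation in $L^2$, there is a $\delta$-admissible scheme with $\mathcal E\geq\ALG-\delta$, $y_r^s\geq1-\delta$, and each $F^s$ bounded and Lipschitz. We may also assume $0<y_0^s<\dots<y_r^s$. Indeed, replacing $M^s$ by $(1-t)M^s+\frac t{r+1}\sum_\ell\tanh\eta_\ell$ achieves this for all but finitely many $t$. Write $\E[M^s\mid\eta_0,\dots,\eta_\ell]=F_\ell^s(\eta_0,\dots,\eta_\ell)$, where $F^s_\ell$ is again bounded and Lipschitz. Put $y_{-1}=0$ and $v_\ell^s=\xi^s(y_{\ell-1})$, so that $0=v_0^s<\dots<v_r^s$. Let $\Delta_\ell$ be the diagonal matrix with entries $v_\ell^{s(i)}-v_{\ell-1}^{s(i)}$.

\emph{The algorithm.} Start from $u_{-1}=0$. For $\ell=0,\dots,r$, let $Q_\ell$ be the orthogonal projection onto $\{u:q(u,u_j)=0\text{ for all }j<\ell\}$, which acts separately on each species, and proceed as follows.
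\begin{enumerate}
\item If $\ell\geq1$, take a fresh standard Gaussian vector $\omega_\ell$ from the seed and set
\[
G_\ell=A_\ell g+(I-Q_\ell)\omega_\ell,\qquad A_\ell=\Delta_\ell^{-1/2}Q_\ell\big(\phi'(u_{\ell-1})-\phi'(u_{\ell-2})\big)^{\mathsf T}.
\]
Note that $\phi'(u)^{\mathsf T}g=\nabla H_g(u)$.
\item For each site $i\in I_s$ define a path $W^i$ up to time $\delta+v_\ell^s$. On $[0,\delta]$ it is a Brownian motion taken from the seed. On $[\delta+v^s_{\ell-1},\delta+v^s_\ell]$ it has total increment $(\Delta_\ell^{1/2}G_\ell)_i$, interpolated by a Brownian bridge from the seed.
\item Let $\eta_{\ell,i}$ be the normalized increment of $W^i$ over $[w^s_{\ell-1},w^s_\ell]$, which is available by admissibility. If $\ell=0$ or the interval is a point, take $\eta_{\ell,i}$ from the seed. Set $\tilde u_{\ell,i}=F_\ell^s(\eta_{0,i},\dots,\eta_{\ell,i})$.
\item Let $u_\ell-u_{\ell-1}$ be $Q_\ell\tilde u_\ell$, rescaled in each species so that its self-overlap is $y_\ell-y_{\ell-1}$. If a block vanishes, use any vector in the range of $Q_\ell$ with this self-overlap.
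\end{enumerate}

\emph{The energy.} By construction $q(u_\ell,u_j)=y_{\min(\ell,j)}$. Hence \eqref{eq:d2} and \eqref{eq:d1} give
\[
A_\ell A_j^{\mathsf T}=\mathbf 1(\ell=j)\,Q_\ell,\qquad A_\ell\,\phi(u_r)=\Delta_\ell^{1/2}(u_r-u_{\ell-1}).
\]
The matrix $A_\ell$ is determined before $G_\ell$ is computed. By induction, given all that is known after step $\ell$, the vector $g$ is Gaussian with mean $\sum_{j\leq\ell}A_j^{\mathsf T}G_j$ and covariance $I-\sum_{j\leq\ell}A_j^{\mathsf T}A_j$, and $G_{\ell+1}$ is a standard Gaussian vector. Therefore the $W^i$ are independent Brownian motions, and
\[
H_g(u_r)=\sum_{\ell=1}^rG_\ell\cdot\Delta_\ell^{1/2}(u_r-u_{\ell-1})+X,\qquad\E X^2\leq CN .
\]
By the law of large numbers $q(\tilde u_\ell,\tilde u_j)\to y_{\min(\ell,j)}$, and so by induction $\|u_\ell-\tilde u_\ell\|\to0$, in probability. In particular $\|u_r-\Pi u_r\|\to0$, and the distance of $\Pi u_r$ from $\Sigma_N$ is at most $\sqrt\delta+o(1)$.

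Let $W$ be the path of one site of species $s$, with $M^s$ realized as above. Since $G_\ell$ is independent of $\tilde u_{\ell-1}$, the law of large numbers and \eqref{eq:lip} give, in probability,
\[
e_g(\Pi u_r)\longrightarrow\sum_s\lambda_s\E\big[M^s\big(h_s+W_{\delta+v_r^s}-W_\delta\big)\big]\geq\mathcal E-\sqrt\delta .
\]
For the inequality we used that $M^s$ is independent of the increments of $W$ after time $w_r^s$.

\emph{Regularity.} With probability tending to one, $\Reg(g)\leq C$, all $\|\omega_\ell\|\leq2$, and all the rescaling factors in the fourth step are at most $2$. For each $N$ fix a value of the seed for which this event, and the conclusions above, still have probability tending to one. Let $\mathcal G$ be the corresponding set of $g$. For $g,g'\in\mathcal G$ and $\|u\|,\|u'\|\leq1$,
\[
|\nabla H_g(u)-\nabla H_{g'}(u')|\leq C|g-g'|+C|u-u'|.
\]
The projection $I-Q_\ell$ is a sum of rank one projections on the blocks of the vectors $u_j-u_{j-1}$, $j<\ell$, whose norms are fixed positive multiples of $\sqrt N$. Hence $|Q_\ell(g)-Q_\ell(g')|_{\rm op}=O(\max_{j<\ell}\|u_j(g)-u_j(g')\|)$, and $Q_\ell$ is only applied to vectors of norm $O(\sqrt N)$. The $\eta_{\ell,i}$ are affine functions of $G_{1,i},\dots,G_{\ell,i}$ with fixed slopes. By induction $u_r$ is $J$-Lipschitz on $\mathcal G$, with $J$ independent of $N$. We extend it to $\R^d$ by Kirszbraun's theorem and compose with $\Pi$. For small $\delta$ this gives the required Lipschitz algorithm $\A$.

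Finally, let $\mathbf p$ be the Hermite expansion of $\A$ truncated at degree $D_0$. By Remark~\ref{rem:hermite}, $\E\|\mathbf p\|^2\leq1$ and $\E\|\Pi\mathbf p-\A\|^2\leq J^2/D_0$. For large $D_0$ the claim for $\Pi\mathbf p$ follows from \eqref{eq:lip} and Markov's inequality. \qed

\subsection{Proof of Proposition \ref{prop:parisi}}

\emph{Ising spins.} The argument is a convex duality of the kind used in \cite{EMS,Mourrat,CGKLM}. Let $W$ be a Brownian motion, and let $(\mathcal F_w)$ be its filtration enlarged by independent randomness at time zero. The stochastic control representation of $\Phi_\zeta$ \cite{AC,EMS}, which follows from It\^o's formula and does not need $\zeta$ to be monotone, reads
\[
\Phi_\zeta(0,h)=\sup_u\E\Big[\Big|h+W_{\xi'(1)}+\int_0^1\xi''\zeta\,u_t\,dt\Big|-\frac12\int_0^1\xi''\zeta\,u_t^2\,dt\Big].
\]
Here $|u_t|\leq1$ is progressively measurable for $(\mathcal F_{\xi'(t)})$. We write $|b|=\max_{|M|\leq1}Mb$ and optimize over $u$ first, which gives $u_t=\E[M\mid\mathcal F_{\xi'(t)}]$. With $\Gamma_M(t)=\E(\E[M\mid\mathcal F_{\xi'(t)}])^2$ we obtain
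\begin{equation}\label{eq:dual}
\mathcal P(\zeta)=\sup_{|M|\leq1}\Big\{\E\big[M(h+W_{\xi'(1)})\big]+\frac12\int_0^1\xi''(t)\zeta(t)\big(\Gamma_M(t)-t\big)\,dt\Big\}.
\end{equation}

Take a $\delta$-admissible scheme with $|M|=1$. We realize $\eta_\ell$ as the normalized increment of $W$ over $[w_{\ell-1},w_\ell]$, and put in $\mathcal F_0$ both $\eta_0$ and the $\eta_\ell$ whose interval is a point. If $\xi'(t)\in[w_{\ell-1},w_\ell]$, then $\xi'(\Gamma_M(t))\geq\xi'(y_{\ell-1})\geq\xi'(t)-\delta$. If $\xi'(t)\geq w_r$, then $\Gamma_M(t)=1$. The inverse of $\xi'$ is uniformly continuous, so $\Gamma_M(t)\geq t-o(1)$ as $\delta\to0$, uniformly in $t$ and in the scheme. Moreover $w_r\leq\xi'(1)+\delta$, so $\mathcal E\leq\E[M(h+W_{\xi'(1)})]+\sqrt\delta$. Now \eqref{eq:dual} gives $\ALG\leq\mathcal P(\zeta)$ for each $\zeta$.

Conversely, let $\mathcal P_*=\inf\mathcal P$, fix $r$ and put $t_\ell=\ell/r$. As $M$ varies, the vectors $(a_0,\dots,a_r)$ given by
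\[
a_0=\E\big[M(h+W_{\xi'(1)})\big],\qquad a_\ell=\frac12\int_{t_{\ell-1}}^{t_\ell}\xi''(t)\big(\Gamma_M(t)-t\big)\,dt
\]
form a bounded set. This set is convex, since two choices of $M$ can be mixed with an $\mathcal F_0$-measurable coin. By \eqref{eq:dual}, the maximum of $a_0+\sum_\ell\zeta_\ell a_\ell$ on its closure is at least $\mathcal P_*$ for every $\zeta\in[0,\infty)^r$. By the minimax theorem the closure contains a point with $a_0\geq\mathcal P_*$ and $a_1,\dots,a_r\geq0$. Since $\Gamma_M$ is nondecreasing, there is then $M$ with $a_0\geq\mathcal P_*-1/r$ and $\Gamma_M(t_\ell)\geq t_\ell-2/r$ for all $\ell$.

Take $w_\ell=\xi'(t_\ell)$, let the $\eta_\ell$ be the normalized increments of $W$, and encode all the remaining randomness in $\eta_0$. Then $y_\ell\geq\Gamma_M(t_\ell)$, so this scheme is $(C/r)$-admissible, and its value is $a_0$. Letting $r\to\infty$ gives $\ALG\geq\mathcal P_*$.

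\medskip\noindent\emph{Spherical spins.} The schemes $M=r^{-1/2}\sum_{\ell=1}^r\eta_\ell$, $w_\ell=\xi'(\ell/r)$ give $\ALG\geq\int_0^1\sqrt{\xi''}$. For the converse, every scheme satisfies $y_\ell-y_{\ell-1}\geq(\E[M\eta_\ell])^2$ by the Cauchy--Schwarz inequality. This is the Gaussian case of the Cram\'er--Rao bound on the gaps used in \cite{CCMT}. With the nondecreasing function $a(t)=\sqrt{\xi''(t)+\delta}$ we get
\[
2\mathcal E\leq\sum_\ell a(y_{\ell-1})(y_\ell-y_{\ell-1})+\sum_\ell\frac{w_\ell-w_{\ell-1}}{a(y_{\ell-1})}.
\]
The first sum is at most $\int_0^1a$. If the scheme is $\delta$-admissible, then $y_{\ell-1}\geq(\xi')^{-1}((w-\delta)_+)$ for $w\leq w_\ell$. The second sum is thus at most $\delta/a(0)+\int_0^1\xi''/a\leq\sqrt\delta+\int_0^1a$. It remains to let $\delta\to0$. \qed

\section{Conclusions and perspectives}\label{sec:conclusions}

For every mixed multi-species model with Ising or spherical spins, the energies below the maximum fall into two regimes. Below $\ALG$ they are reached by polynomials of bounded degree. Above $\ALG$ they require a degree proportional to $N$, which is also enough to approach the maximum. The reason is Theorem~\ref{thm:sync}: a weakly stable algorithm carries a multiscale measure of subextensive cost, whose overlap is synchronized with the scales and has only small gaps.

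Our results concern algorithms of small sensitivity. They are not a lower bound against all polynomial time algorithms, and they do not cover a discontinuous post-processing that amplifies very small changes of a polynomial. The constant $c$ in Theorem~\ref{thm:chaos} also degenerates very fast as $\varepsilon\to0$. Its true dependence on $\varepsilon$ would describe how the required degree grows just above the threshold.

Since Theorem~\ref{thm:sync} does not involve the Hamiltonian, it can be applied to other problems with Gaussian data, such as perceptron models, once the analogue of Proposition~\ref{prop:energy} is available. For sparse graphs and random constraint satisfaction problems one would first need a version of Lemma~\ref{lem:scale} for resampling noise.

\begin{thebibliography}{99}

\bibitem{AC} A. Auffinger, W.-K. Chen, Parisi formula for the ground state energy in the mixed $p$-spin model. Ann. Probab. 45 (2017).

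\bibitem{Subag} E. Subag, Following the ground states of full-RSB spherical spin glasses. Comm. Pure Appl. Math. 74 (2021).

\bibitem{Montanari} A. Montanari, Optimization of the Sherrington--Kirkpatrick Hamiltonian. Proc. FOCS (2019).

\bibitem{EMS} A. El Alaoui, A. Montanari, M. Sellke, Optimization of mean-field spin glasses. Ann. Probab. 49 (2021).

\bibitem{SellkeField} M. Sellke, Optimizing mean field spin glasses with external field. Electron. J. Probab. 29 (2024).

\bibitem{HS3} B. Huang, M. Sellke, Optimization algorithms for multi-species spherical spin glasses. J. Stat. Phys. 191 (2024).

\bibitem{Lopatto} P. Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.

\bibitem{Chen} H.-B. Chen, FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.

\bibitem{GS} D. Gamarnik, M. Sudan, Limits of local algorithms over sparse random graphs. Ann. Probab. 45 (2017).

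\bibitem{HS1} B. Huang, M. Sellke, Tight Lipschitz hardness for optimizing mean field spin glasses. Comm. Pure Appl. Math. 78 (2025).

\bibitem{HS2} B. Huang, M. Sellke, Algorithmic threshold for multi-species spherical spin glasses. arXiv:2303.12172.

\bibitem{Wein} A. S. Wein, Computational complexity of statistics: new insights from low-degree polynomials. arXiv preprint (2025).

\bibitem{GJW} D. Gamarnik, A. Jagannath, A. S. Wein, Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics. SIAM J. Comput. 53 (2024).

\bibitem{HS4} B. Huang, M. Sellke, Strong low degree hardness for stable local optima in spin glasses. arXiv:2501.06427.

\bibitem{SellkeLD} M. Sellke, Tight low degree hardness for optimizing pure spherical spin glasses. arXiv preprint (2025).

\bibitem{CM} P. Contucci, E. Mingione, A multi-scale spin-glass mean-field model. Comm. Math. Phys. 368 (2019).

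\bibitem{CCMT} F. Camilli, P. Contucci, E. Mingione, D. Tantari, On the phase diagram of the multiscale mean-field spin-glass. arXiv preprint (2024).

\bibitem{Panchenko} D. Panchenko, The free energy in a multi-species Sherrington--Kirkpatrick model. Ann. Probab. 43 (2015).

\bibitem{MontanariPin} A. Montanari, Estimating random variables from random sparse observations. Eur. Trans. Telecommun. 19 (2008).

\bibitem{RT} P. Raghavendra, N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies. Proc. SODA (2012).

\bibitem{SubagFEL} E. Subag, Free energy landscapes in spherical spin glasses. arXiv:1804.10576.

\bibitem{CPS} W.-K. Chen, D. Panchenko, E. Subag, The generalized TAP free energy. Comm. Pure Appl. Math. 76 (2023).

\bibitem{Bolthausen} E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington--Kirkpatrick model. Comm. Math. Phys. 325 (2014).

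\bibitem{Mourrat} J.-C. Mourrat, Un-inverting the Parisi formula. Ann. Inst. Henri Poincar\'e Probab. Stat. (2025).

\bibitem{CGKLM} H.-B. Chen, A. Guionnet, J. Ko, B. Lacroix-A-Chez-Toine, J.-C. Mourrat, One-sided large deviations for the ground-state energy of spin glasses. arXiv:2603.06368.

\end{thebibliography}

\end{document}
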